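\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
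\newcommand{\diag}{\mathrm{diag}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\nrd}{\mathrm{nrd}}
\DeclareMathOperator*{\Res}{Res}

\title{Density theorems for $\mathrm{SL}(n)$ in the discriminant aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Sarnak--Xue density hypothesis for the lattices $\mathrm{SL}_n(\mathcal{O}_F)$ with $n\ge 3$, uniformly as $F$ runs through the number fields of a given degree. The representations need not be spherical, and for $n\ge 4$ our exponent is smaller than the conjectured one. We also show that the number of cusp forms which miss temperedness by $\sigma$ is $O(\mathrm{vol}^{1-2\sigma^2+\epsilon})$. This saving, unlike the conjectured one, does not decay with the rank. The same bounds hold for the unit groups of maximal orders in division algebras of odd prime degree. The proofs use a Poincar\'e series placed in the cusp by means of the different of $F$, whose norm we bound by counting the rational lines of small height in an $\mathcal{O}_F$-lattice.
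\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $G$ be a semisimple Lie group and $\Gamma<G$ a lattice. For an irreducible unitary representation $\pi$ of $G$ let $m(\pi,\Gamma)$ be its multiplicity in $L^2(\Gamma\backslash G)$, and let $p(\pi)$ be the infimum of the $p\ge 2$ for which $\pi$ has a non-zero matrix coefficient in $L^p(G)$. Thus $p(\pi)=2$ for tempered $\pi$, and $p(\pi)=\infty$ for the trivial representation. We write $\hat{G}_R$ for the set of $\pi$ whose infinitesimal character has norm at most $R$. A family of lattices satisfies the \emph{density hypothesis} if
\begin{equation}\label{hypothesis}
\sum_{\pi\in\hat{G}_R,\ p(\pi)\ge p}m(\pi,\Gamma)\ll_{G,R,\epsilon}\vol(\Gamma\backslash G)^{2/p+\epsilon}
\end{equation}
uniformly in the family. This goes back to Sarnak and Xue \cite{Sa,SX}. It can replace the Ramanujan conjecture in many applications, see \cite{GK}.

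Most of the work on \eqref{hypothesis} concerns congruence subgroups of one fixed lattice. For the subgroups of $\SL_n(\Z)$ we mention \cite{Bl,AB,As,ABN}. Following Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM}, a family of not necessarily commensurable lattices is called \emph{horizontal}. The basic example is
$$\SL_n(\cO_F)<\SL_n(\R)^a\times\SL_n(\C)^b,$$
where $F$ runs through the number fields of signature $(a,b)$. These lattices have no level, and their covolume grows only because the discriminant of $F$ does. The purpose of this article is to prove \eqref{hypothesis} for this family when $n\ge 3$, and to show that much more is true in large rank.

\subsection{Main Theorems}\label{set-up}
We fix $n\ge 3$ and $G:=\SL_n(\R)^a\times\SL_n(\C)^b$ with $a+b\ge 1$. Let $F$ be a number field of signature $(a,b)$. Let $A$ be a central simple algebra of degree $n$ over $F$, which is a division algebra at each place of a finite set $S$ of finite places and is split at all other places. If $n$ is prime then every algebra of degree $n$ has this form. The elements of reduced norm one in a maximal order $\Lambda\subset A$ form a lattice $\Gamma<G$. We denote by $\cL$ the family of all these lattices, as $F$, $A$ and $\Lambda$ vary. The lattices $\SL_n(\cO_F)$ occur for $S=\emptyset$, while $\Gamma$ is cocompact for $S\neq\emptyset$.

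Let $D$ be the absolute value of the discriminant of $F$, and let $q_v$ be the norm of a finite place $v$. We put
\begin{equation}\label{defn-Q-V}
Q:=D\prod_{v\in S}q_v,\qquad V_r:=D^{(r-1)/2}Q^{r(r-1)/2},\qquad V:=V_n.
\end{equation}
Up to a constant depending on $G$, the covolume of $\Gamma$ equals
$$D^{(n^2-1)/2}\prod_{i=2}^n\zeta_F(i)\prod_{v\in S}\prod_{i=1}^{n-1}(q_v^i-1),$$
see \cite[Theorem 3.7]{Pr}. Hence
\begin{equation}\label{volume}
V^{1-\epsilon}\ll\vol(\Gamma\backslash G)\ll V,\qquad Q\le V\le Q^{(n^2-1)/2}.
\end{equation}
By $m_0(\pi,\Gamma)$ we mean the multiplicity of $\pi$ in the space of cusp forms if $S=\emptyset$, and in the orthogonal complement of the constants if $S\neq\emptyset$.

\subsection{The density hypothesis in a horizontal family}
We define
$$\alpha_3:=1,\qquad\alpha_4:=\frac{16}{15},\qquad\alpha_n:=\frac{2(n-1)}{n+1}\quad(n\ge 5).$$

\begin{theorem}\label{density}
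Let $R>0$ and $2\le p\le\infty$. For all $\Gamma\in\cL$ we have
\begin{align}
\sum_{\pi\in\hat{G}_R,\ p(\pi)\ge p}m_0(\pi,\Gamma)&\ll_{G,R,\epsilon}\vol(\Gamma\backslash G)^{1-\alpha_n(1-2/p)+\epsilon},\label{density-cusp}\\
\sum_{1\neq\pi\in\hat{G}_R,\ p(\pi)\ge p}m(\pi,\Gamma)&\ll_{G,R,\epsilon}\vol(\Gamma\backslash G)^{1-\min(\alpha_n,3/2)(1-2/p)+\epsilon}.\label{density-disc}
\end{align}
In particular, the lattices $\SL_n(\cO_F)$ satisfy the density hypothesis \eqref{hypothesis}.
\end{theorem}

The hypothesis corresponds to the value $1$ in place of $\alpha_n$. So Theorem \ref{density} has the conjectured exponent for $n=3$ and a better one for every $n\ge 4$.

The closest earlier result is \cite[Theorem 1]{FHMM}. It proves the spherical density hypothesis for horizontal families of cocompact lattices in $\SL_2(\R)^a\times\SL_2(\C)^b$ by means of the trace formula. The limit multiplicity property for $\SL_2(\cO_F)$ with varying $F$ is studied in \cite{Ma}. For $n\ge 3$, Assing, Blomer and Nelson \cite{ABN} prove a spherical density theorem for the principal congruence subgroups of $\SL_n(\Z)$, and of the unit group of a \emph{fixed} order in a division algebra over $\Q$. In \cite[\S1.4--\S1.5]{ABN} they ask for a bound as the order varies. They also ask for versions over number fields, in terms of $p(\pi)$, and for non-spherical representations. Theorem \ref{density} answers these questions for the lattices in $\cL$. When $F=\Q$ the forms that we count have Iwahori level, and a spherical density theorem for such levels is due to Assing \cite{As}. For density theorems in archimedean aspects we refer to \cite{J,AJ}.

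\subsection{A saving independent of the rank}
Each local component $\pi_v$ of $\pi$ has real Langlands exponents $\sigma_1(\pi_v)\ge\dots\ge\sigma_n(\pi_v)$, see \S\ref{automorphic-forms}. We put $\sigma(\pi):=\max_v\sigma_1(\pi_v)$. This vanishes for tempered $\pi$, and it is less than $1/2$ if $m_0(\pi,\Gamma)>0$. Lemma \ref{exponent-vs-p} shows that $1-2/p(\pi)\le 4\sigma(\pi)/n$. So for cusp forms the saving predicted by \eqref{hypothesis} tends to zero as $n$ grows. The next theorem does not have this defect.

\begin{theorem}\label{rank-free}
Let $R>0$ and $0\le\sigma\le 1/2$. For all $\Gamma\in\cL$ we have
$$\sum_{\pi\in\hat{G}_R,\ \sigma(\pi)\ge\sigma}m_0(\pi,\Gamma)\ll_{G,R,\epsilon}\vol(\Gamma\backslash G)^{1-\beta+\epsilon},\qquad\beta:=\max\left(2\sigma^2,\,4\sigma^2-\frac{1}{n-1}\right).$$
\end{theorem}

As $n\to\infty$ the exponent tends to $1-4\sigma^2$. This is the exponent in Carlson's bound for the number of zeros of the Riemann zeta function to the right of $1/2+\sigma$. In \cite{Bl,AB,ABN} the saving in the exponent of the volume is $O(\sigma/n)$. Lichtman and Pascadi \cite{LP} obtain density theorems over $\Q$ from Rankin--Selberg $L$-functions. Their method is strongest when $\sigma$ is close to $1/2$, and we claim no improvement on it there.

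\begin{remark}
The implied constants are ineffective, because we use the Brauer--Siegel theorem. We do not track their dependence on $R$ or on the degree of $F$. We also do not treat non-maximal orders, or algebras of composite degree which at some place are neither split nor division.
\end{remark}

\subsection{Poincar\'e series and lines of small height}
We briefly describe the method. By the Jacquet--Langlands correspondence it is enough to count cusp forms on $\GL(n)$ over $F$. We do this by applying Bessel's inequality to a Poincar\'e series. As in \cite{Bl}, the non-tempered forms are amplified by the growth of their Whittaker functions at small arguments.

The conductor of the standard additive character of $F$ is the inverse different. For this reason the first Fourier coefficient of a cusp form is read off at a point high in the cusp, where every simple root has size $Q$. If the amplifier is short, the product formula shows that only the identity contributes to the norm of the Poincar\'e series. Here we use the argument of Jana \cite[Lemmata 3.2 and 3.3]{J}, which combines a support condition on the last row with the compatibility condition for Kloosterman sums. This gives Theorem \ref{density}.

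For Theorem \ref{rank-free} the amplifier is much longer, and the support of the Poincar\'e series covers the quotient many times. The sum over the mirabolic subgroup is still exactly orthogonal. The remaining overlap at a point is bounded by the number of rational lines of small height in the corresponding $\cO_F$-lattice. For $\GL(2)$ this way of bounding Fourier coefficients is classical, see \cite[\S3.2]{Iw}. The number of lines is very large deep in the cusp, but cusp forms are negligible there. We make this precise, uniformly in $F$, with the canonical polygon of Stuhler and Grayson \cite{Gr}.

\section{Preliminary set-up}

\subsection{Basic notations}
Implied constants may depend on $G$, $R$ and $\epsilon$, but never on $F$ or $S$. We put $d:=[F:\Q]$. Let $\A$ be the adele ring of $F$ and $\A^1$ the group of ideles of norm one. Absolute values are normalized so that the product formula holds. Let $\psi$ be the standard character of $\Q\backslash\A_\Q$ composed with the trace. At a finite place $v$ the largest fractional ideal on which $\psi_v$ is trivial is $\mathfrak{p}_v^{-d_v}$, where $\prod_vq_v^{d_v}=D$.

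We work on $\GL_r$ with $2\le r\le n$. The ranks $r<n$ are needed only for the residual spectrum. Let $Z$ be the centre and $N$ the upper triangular unipotent subgroup, on which we put $\psi(u):=\psi(\sum_iu_{i,i+1})$. Let $K_v$ be the standard maximal compact subgroup of $\GL_r(F_v)$. For diagonal $t$ we write $\delta(t):=\prod_{i<l}|t_i/t_l|$. The group acts on row vectors, whose standard basis is $e_1,\dots,e_r$, and $P$ denotes the stabilizer of the line spanned by $e_r$.

We give volume one to $\cO_v^\times$, to $K_v$ and to $N(F)\backslash N(\A)$, and we fix Haar measures on $\R^\times$ and $\C^\times$. On $N(F_v)\backslash\GL_r(F_v)$ we use the measure $\delta(t)^{-1}dt\,d\kappa$ in the Iwasawa coordinates $t\kappa$. These choices determine the measure on
$$[\GL_r]:=Z(\A)\GL_r(F)\backslash\GL_r(\A),$$
and we take norms and inner products of automorphic functions with respect to it. The class number formula and the Brauer--Siegel theorem for fields of fixed degree give
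\begin{equation}\label{brauer-siegel}
D^{1/2-\epsilon}\ll c_F:=\vol(F^\times\backslash\A^1)\ll D^{1/2+\epsilon}.
\end{equation}

\subsection{Automorphic forms}\label{automorphic-forms}
Let $v\mid\infty$. An irreducible unitary representation $\Pi_v$ of $\GL_r(F_v)$ is the Langlands quotient of a representation induced from $\bigotimes_i\tau_i|\det|_v^{x_i}$. Here $x_i\in\R$ and $\tau_i$ is a unitary square-integrable representation of $\GL_{r_i}(F_v)$. We list each $x_i$ with multiplicity $r_i$ to obtain the \emph{exponents} $\sigma_1\ge\dots\ge\sigma_r$. Unitarity gives $\sigma_i=-\sigma_{r+1-i}$. The exponents of the trivial representation form the vector $\rho_r:=(\frac{r-1}{2},\dots,\frac{1-r}{2})$. We put
$$\lambda_j(\Pi_v):=\sigma_1+\dots+\sigma_j,$$
and we call $j\in\{1,\dots,r-1\}$ a \emph{break} if $\sigma_j>\sigma_{j+1}$. The vector of exponents lies in the convex hull of the permutations of $\theta\rho_r$, where $\theta\ge0$, if and only if $2\lambda_j\le\theta j(r-j)$ for all $j$.

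An irreducible unitary representation of $\SL_r(F_v)$ occurs in some $\Pi_v$, which is unique up to a unitary twist. We give it the exponents of $\Pi_v$.

\begin{lemma}\label{exponent-vs-p}
Let $\pi$ be an irreducible unitary representation of $G$ with $p(\pi)\ge p>2$. Then for some $v\mid\infty$ there is a break $j\le n/2$ of $\pi_v$ with
$$2\lambda_j(\pi_v)\ge(1-2/p)\,j(n-j).$$
\end{lemma}

\begin{proof}
Let $\theta$ be the maximum of $2\lambda_j(\pi_v)/(j(n-j))$ over all $v$ and $j$. The $K_v$-finite matrix coefficients of $\pi_v$ are majorized by the spherical function $\phi_x$, where $x$ is the vector of exponents, see \cite[Chapter VII, \S8]{Kn}. As a function of real $x$ this is Weyl invariant and logarithmically convex, and $\phi_{\rho_n}=1$. If $\theta<1$ it follows that $\phi_x\le\phi_{\theta\rho_n}\le\phi_0^{1-\theta}$. Since $\phi_0\in L^{2+\epsilon}$, we get $2/p(\pi)\ge1-\theta$. So in all cases $\theta\ge 1-2/p>0$.

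By symmetry the maximum is attained at some $j\le n/2$. If $j$ were not a break, we would have $2\lambda_j=\lambda_{j-1}+\lambda_{j+1}\le\theta(j(n-j)-1)$, which is false.
\end{proof}

Let $\cA_r$ be the set of unitary cuspidal representations $\Pi$ of $\GL_r(\A)$ such that
\begin{itemize}
\item $\Pi_v$ is unramified at the finite places $v\notin S$,
\item $\Pi_v$ is an unramified twist of the Steinberg representation $\St$ for $v\in S$,
\item the restriction of $\Pi_\infty$ to $\SL_r(F_\infty)$ has infinitesimal character of norm at most $R$.
\end{itemize}
For $v\mid\infty$ and $\eta\ge 0$ let $\cA_r(v,j,\eta)$ be the subset on which $j$ is a break of $\Pi_v$ and $\lambda_j(\Pi_v)\ge\eta$. For cuspidal $\Pi$ the component $\Pi_v$ is generic, so it equals the full induced representation. By \cite{LRS} and \cite[Proposition 3.3]{MS} it satisfies
\begin{equation}\label{towards-ramanujan}
\sigma_1(\Pi_v)\le\frac12-\frac{1}{r^2+1}.
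\end{equation}
For $r=2$ one has $\sigma_1(\Pi_v)\le 7/64$ by \cite{BB}.

Let $\cC:=\A^\times/F^\times\hat{\cO}_F^\times$, and let $\cX$ be its group of unitary characters. Then $\cX$ is the product of $\R\times\Z^{d-1}$ with a finite group. It acts on $\cA_r$ by twisting, and it contains the central characters of all $\Pi\in\cA_r$.

\begin{lemma}\label{twists}
Let $\cB\subseteq\cA_r$ be stable under $\cX$, and let $\cB_\omega$ be the subset with central character $\omega$. Then $|\cB/\cX|\ll\sup_\omega|\cB_\omega|$.
\end{lemma}

\begin{proof}
We first recall that a cuspidal $\Pi$ on $\GL_r$ has at most $r^2$ self-twists. If there is a non-trivial one then there is one of prime order $\ell$, and it defines a cyclic extension $F'/F$. By \cite[Chapter 3, Theorem 4.2]{AC} the base change of $\Pi$ to $F'$ is the isobaric sum of the $\ell$ conjugates of a cuspidal $\Pi'$ on $\GL_{r/\ell}$. The self-twists of $\Pi$ permute these conjugates. The stabilizer of $\Pi'$ has index at most $\ell$, and it maps to the self-twists of $\Pi'$ with kernel of order $\ell$. The claim follows by induction on $r$.

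Now we let $\omega$ run through representatives of $\cX/\cX^r$, whose number is $r^{d-1}|\cX[r]|$. Every orbit in $\cB$ meets one of these sets $\cB_\omega$, and it does so in at least $|\cX[r]|/r^2$ elements.
\end{proof}

\subsection{Rankin--Selberg integrals}
Let $\Phi_v$ be the characteristic function of $\cO_v^r$ for finite $v$, and the standard Gaussian on $F_v^r$ for $v\mid\infty$. For a Whittaker function $W$ on $\GL_r(F_v)$ we define
$$\Psi_v(s,W):=\int_{N(F_v)\backslash\GL_r(F_v)}|W(g)|^2\Phi_v(e_rg)|\det g|_v^s\,dg$$
for large $\Re(s)$, and elsewhere by meromorphic continuation.

Let $\varphi\in\Pi$ be a smooth cusp form whose Whittaker function
$$W_\varphi(g):=\int_{N(F)\backslash N(\A)}\varphi(ug)\overline{\psi(u)}\,du$$
factors as $\prod_vW_v$. By \cite[\S4]{JS} the product $\prod_v\Psi_v(s,W_v)$ is the integral of $|\varphi|^2$ against the Eisenstein series
$$|\det g|^s\int_{F^\times\backslash\A^\times}\sum_{0\neq x\in F^r}\Phi(zxg)|z|^{rs}\,d^\times z,\qquad\Phi:=\prod_v\Phi_v.$$
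Its residue at $s=1$ is $c_F\hat{\Phi}(0)/r$. The Fourier transform is taken with respect to the self-dual measure, so $\hat\Phi(0)\asymp D^{-r/2}$. Therefore
\begin{equation}\label{norm-formula}
\|\varphi\|^2\asymp\frac{D^{r/2}}{c_F}\Res_{s=1}\prod_v\Psi_v(s,W_v).
\end{equation}

The conductor exponent of $\St\times\St$ is $r(r-1)$. Hence for $\Pi\in\cA_r$ the analytic conductor of $\Pi\times\tilde\Pi$, with the discriminant included, is $O(Q^{r^2})$. Li's bound \cite{Li} holds with a constant that depends on $F$ only through its degree, see \cite[Lemma 3.2]{HT}. For the finite part of the $L$-function it gives
\begin{equation}\label{li-bound}
\Res_{s=1}L(s,\Pi\times\tilde\Pi)\ll Q^\epsilon.
\end{equation}

\subsection{Heights and slopes}\label{heights}
On $F_v^r$ and its exterior powers let $\|\cdot\|_v$ be the maximum norm for finite $v$, the Euclidean norm for real $v$, and the square of the Hermitian norm for complex $v$. An element $g\in\GL_r(\A)$ puts the norms $\|xg_v\|_v$ on $F^r$. Subspaces and quotients of $F^r$ inherit norms. The height of a subspace $E$ with basis $x_1,\dots,x_i$ is
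$$H_g(E):=\prod_v\|x_1g_v\wedge\dots\wedge x_ig_v\|_v.$$
We have $H_g(0)=1$, $H_g(F^r)=|\det g|$ and $H_{\gamma g}(E)=H_g(E\gamma)$ for $\gamma\in\GL_r(F)$. A quotient $E/E'$ has height $H_g(E)/H_g(E')$.

The \emph{canonical polygon} of $g$ is the lower convex hull of the points $(\dim E,\log H_g(E))$. We denote its slope over $[i-1,i]$ by $\mu_i=\mu_i(g)$, so that $\mu_1\le\dots\le\mu_r$. The same definition applies to subspaces and quotients. We use the following two facts from \cite[\S1]{Gr}.
\begin{itemize}
\item If $\mu_i<\mu_{i+1}$ then exactly one subspace $E$ of dimension $i$ lies on the polygon. The slopes of $E$ are $\mu_1,\dots,\mu_i$, and those of $F^r/E$ are $\mu_{i+1},\dots,\mu_r$.
\item Conversely, if all slopes of a subspace $E$ are smaller than all slopes of $F^r/E$, then $E$ is a vertex of the polygon.
\end{itemize}

We also need the simplest case of Bost's slope inequality. Let $\xi:E\to E'$ be a non-zero $F$-linear map between two such normed spaces, and let $\|\xi\|$ be the product of its local operator norms. Then
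\begin{equation}\label{slope-inequality}
\log\|\xi\|\ge\mu_{\min}(E')-\mu_{\max}(E).
\end{equation}
Indeed, if $\xi$ has rank $l$ then
$$e^{l\mu_{\min}(E')}\le H(\xi E)\le\|\xi\|^lH(E)/H(\ker\xi)\le\|\xi\|^le^{l\mu_{\max}(E)}.$$

\subsection{Poincar\'e series}\label{poincare}
Let $\omega\in\cX$, and let $\cT$ be the product of $Z(\A)N(\A)$ with a compact subset of $\GL_r(\A)$. Let $f$ be a continuous function supported on $\cT$ which satisfies
\begin{equation}\label{equivariance}
f(zug)=\omega(z)\psi(u)f(g),\qquad z\in Z(\A),\ u\in N(\A).
\end{equation}
Norms and inner products of such functions are taken over $Z(\A)N(\A)\backslash\GL_r(\A)$. The Poincar\'e series
$$\cP_f(g):=\sum_{\gamma\in Z(F)N(F)\backslash\GL_r(F)}f(\gamma g)$$
is a locally finite sum, and it has compact support in $[\GL_r]$. For a cusp form $\varphi$ with central character $\omega$, unfolding gives $\langle\varphi,\cP_f\rangle=\langle W_\varphi,f\rangle$. We measure the overlap by
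$$\cN(g):=|\{P(F)\gamma\in P(F)\backslash\GL_r(F)\mid P(F)\gamma g\cap\cT\neq\emptyset\}|,$$
which is a function on $[\GL_r]$.

\begin{lemma}\label{overlap}
For every measurable $\cS\subseteq[\GL_r]$ we have
$$\|1_{\cS}\cP_f\|^2\le\|f\|^2\sup_{g\in\cS}\cN(g).$$
\end{lemma}

\begin{proof}
Let $\Xi(g)$ be the sum of $f(\gamma g)$ over $\gamma\in Z(F)N(F)\backslash P(F)$. By Cauchy--Schwarz,
$$|\cP_f(g)|^2\le\cN(g)\sum_{\gamma\in P(F)\backslash\GL_r(F)}|\Xi(\gamma g)|^2.$$
The integral of the last sum over $[\GL_r]$ unfolds to $\langle W_\Xi,f\rangle$, where $W_\Xi$ is defined in the same way as $W_\varphi$. So it suffices to show that $W_\Xi=f$.

The double cosets $Z(F)N(F)\backslash P(F)/N(F)$ are represented by monomial matrices $\gamma$. Let the $i$-th column of $\gamma$ have the entry $c_i$ in the row $w(i)$, so that $w(r)=r$. With $N_\gamma:=N\cap\gamma^{-1}N\gamma$, the double coset of $\gamma$ contributes
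$$\int_{N_\gamma(F)\backslash N(\A)}f(\gamma ug)\overline{\psi(u)}\,du$$
to $W_\Xi(g)$. This vanishes unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $N_\gamma(\A)$. Assume that this holds, and that $w$ fixes $i+1,\dots,r$. Then $w(i)<w(i+1)$, so the root group at the position $(i,i+1)$ lies in $N_\gamma$. Comparing the two characters on it gives $w(i)=i$ and $c_i=c_{i+1}$. By descending induction $\gamma$ is scalar, and then its contribution is $f(g)$.
\end{proof}

\section{Construction of the test vectors}

\subsection{Local computation at the finite places}
Let $v$ be finite, with uniformizer $\varpi_v$. We put $c_v:=1$ for $v\in S$ and $c_v:=0$ otherwise, and we define
$$t_v:=\diag(x_v^{r-1},\dots,x_v,1),\qquad x_v:=\varpi_v^{-d_v-c_v}.$$
Note that $\prod_{v<\infty}|x_v|_v=Q$.

For $v\notin S$ the next lemma is the unramified computation of \cite{JS}. Test vectors for pairs of Steinberg representations are given in \cite{BK}, and the comparison of Laurent coefficients through the functional equation is also used in \cite{Ka}. We give the proof because we need the exact constant.

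\begin{lemma}\label{finite-place}
Let $\Pi\in\cA_r$. Let $W\neq0$ be a vector in the Whittaker model of $\Pi_v$ which is fixed by $K_v$ if $v\notin S$, and by the standard Iwahori subgroup if $v\in S$. Then
$$\Psi_v(s,W)=|\det t_v|_v^s\,L(s,\Pi_v\times\tilde\Pi_v)\,\delta(t_v)^{-1}\int_{K_v}|W(t_v\kappa)|^2d\kappa.$$
In particular, the last integral is non-zero.
\end{lemma}

\begin{proof}
Translating $W$ on the left by $\diag(\varpi_v^{-(r-1)d_v},\dots,\varpi_v^{-d_v},1)$, we reduce to the case $d_v=0$. We write $X:=q_v^s$ and $l:=c_vr(r-1)/2$.

The vector $W$ is fixed by the principal congruence subgroup of level $\mathfrak{p}_v^{c_v}$, which is normal in $K_v$. Hence for $y$ diagonal and $\kappa\in K_v$, the equivariance under $N(F_v)$ shows that $W(y\kappa)=0$ unless $|y_i/y_{i+1}|_v\le q_v^{c_v}$ for all $i$. The function $\Phi_v$ imposes $|y_r|_v\le 1$. So on the support of the integrand we have $|\det y|_v\le q_v^l$, with equality only if $y$ and $t_v$ agree up to units.

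Now $R(X):=\Psi_v(s,W)/L(s,\Pi_v\times\tilde\Pi_v)$ is a Laurent polynomial by \cite[Theorem 2.7]{JPSS}. The reciprocal of the $L$-factor is a polynomial in $X^{-1}$ with constant term one. Thus $R$ involves no power of $X$ above $X^l$, and the coefficient of $X^l$ is $\delta(t_v)^{-1}\int_{K_v}|W(t_v\kappa)|^2d\kappa$.

The same argument applies to the Laurent polynomial $\tilde{R}$ attached to $\tilde W(g):=W(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element. Since $\hat\Phi_v=\Phi_v$ and $\Pi_v\times\tilde\Pi_v$ has conductor exponent $2l$, the local functional equation \cite[Theorem 2.7]{JPSS} reads
$$\tilde{R}(q_v/X)=CX^{-2l}R(X),\qquad C\neq 0.$$
The left side involves no power below $X^{-l}$. So $R$ involves no power below $X^l$, and it is a monomial.
\end{proof}

\subsection{Local computation at the infinite places}
Let $v\mid\infty$, and let $B_v$ be the group of lower triangular matrices in $\SL_r(F_v)$. We call a compact neighbourhood $\cV_v$ of $1$ in $B_v$ \emph{small} if $\cV_v\cV_v^{-1}$ contains no scalar other than $1$, and the off-diagonal entries of its elements have absolute value less than $1$.

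\begin{lemma}\label{infinite-place}
There is a small neighbourhood $\cV_v$, depending only on $r$, $R$ and $F_v$, such that for every $\Pi\in\cA_r$ the Whittaker model of $\Pi_v$ contains a smooth vector $W$ with the following properties.
\begin{enumerate}
\item Let $t=\diag(y^{-1}I_j,I_{r-j})$ with real $y\ge 1$, where $y=1$ or $j$ is a break of $\Pi_v$. Then there is a complex number $\zeta$ of modulus one such that
$$\Re(\zeta W(tb))\ge\tfrac12\,\delta(t)^{1/2}\,|y|_v^{\lambda_j(\Pi_v)},\qquad b\in\cV_v.$$
\item For every $\cD$ in the enveloping algebra of the real Lie algebra $\mathfrak{sl}_r(F_v)$, the function $\Psi_v(s,\cD W)$ is holomorphic at $s=1$ and $\Psi_v(1,\cD W)\ll_{\cD}1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Neither assertion changes under a unitary twist. After such a twist $\Pi_v$ is the representation $I_\nu$ induced from $\tau_\nu:=\bigotimes_i\tau_i|\det|_v^{\nu_i}$. Here $\tau=\bigotimes_i\tau_i$ is a unitary square-integrable representation of a standard Levi subgroup $L$, taken from a finite list. By \eqref{towards-ramanujan} the parameter $\nu$ lies in a compact subset of $\Omega:=\{\nu\mid|\Re\nu_i|<1/2\text{ for all }i\}$. The list and the compact set depend only on $r$, $R$ and $F_v$, so we may fix $\tau$. As $\Pi_v$ is irreducible, we may induce from the \emph{lower} parabolic subgroup $\bar{P}_L$ and order the blocks so that $\Re\nu_i$ increases with $i$.

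Let $U$ be the unipotent radical of the upper parabolic subgroup with Levi $L$. We fix a Whittaker functional $\ell$ of $\tau$ and a smooth vector $x$ with $\ell(x)=1$. The Whittaker function of $\phi\in I_\nu$ is the Jacquet integral
$$g\mapsto\int_U\ell(\phi(ug))\overline{\psi(u)}\,du,$$
which continues holomorphically to all $\nu$, see \cite[Theorem 15.4.1]{Wa}. We choose $0\le\phi_0\in C_c^\infty(U)$ with integral one. We take its support so small that $\Re\psi(tut^{-1})\ge3/4$ on it for all $j$ and all $y\ge1$. This is possible because conjugation by $t$ does not enlarge any entry of $u$. Let $\phi_\nu\in I_\nu$ be the section supported on the open cell $\bar P_LU$ with $\phi_\nu(u)=\phi_0(u)x$. It is holomorphic in $\nu$. We let $W$ be its Whittaker function.

(1) The matrix $t$ is central in $L$. Indeed, if $j$ is a break then by the symmetry of the exponents the $j$ smallest ones fill whole blocks, and their sum is $-\lambda_j(\Pi_v)$. So $\tau_\nu(t)$ is a scalar of modulus $|y|_v^{\lambda_j(\Pi_v)}$. For $b$ near $1$ the function $u\mapsto\phi_\nu(ub)$ is supported in a fixed compact set. Hence the Jacquet integral at $tb$ converges for every $\nu$, and the substitution $u\mapsto tut^{-1}$ gives
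$$W(tb)=\delta(t)^{1/2}\tau_\nu(t)\int_U\ell(\phi_\nu(ub))\overline{\psi(tut^{-1})}\,du.$$
At $b=1$ the integral has real part at least $3/4$. For other $b$ it differs from this value by at most $\int_U|\ell(\phi_\nu(ub))-\phi_0(u)|\,du$. This tends to zero as $b\to1$, uniformly for $\nu$ in a compact set, which proves (1).

(2) Let $W_\nu$ be the Whittaker function of the holomorphic section $\cD\phi_\nu$. It is holomorphic in $\nu$. It and all its derivatives have moderate growth with a common exponent, locally uniformly in $\nu$. It therefore decays rapidly when a simple root is large, again locally uniformly. So for $\nu,\nu'$ in a relatively compact open subset of $\Omega$ and large $\Re(s)$, the function
$$J(s,\nu,\nu'):=\frac{1}{L(s,I_\nu\times\overline{I_{\bar\nu'}})}\int_{N(F_v)\backslash\GL_r(F_v)}W_\nu(g)\overline{W_{\bar\nu'}(g)}\Phi_v(e_rg)|\det g|_v^s\,dg$$
is jointly holomorphic. For fixed $\nu,\nu'$ it is entire in $s$ by \cite[Theorem 2.1]{Ja}. By Hartogs' lemma \cite[\S2.2]{Ho} the continuation is jointly holomorphic. In particular $J(1,\nu,\bar\nu)$ is bounded on compact subsets of $\Omega$. The factor $L(1,I_\nu\times\overline{I_\nu})$ is a product of Gamma functions at points with positive real part, so it is bounded there too. This proves (2).
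\end{proof}

\subsection{The global test function}
We fix $\omega\in\cX$, a place $v_0\mid\infty$, an index $1\le j\le r-1$ and a number $Y\ge 1$. We put $t_{v_0}:=\diag(y^{-1}I_j,I_{r-j})$, where $y\ge1$ is real with $|y|_{v_0}=Y$. We put $t_v:=1$ at the other infinite places. The diagonal matrix $\bt:=(t_v)_v$ has entries $\bt_i\in\A^\times$ with $\bt_r=1$ and
\begin{equation}\label{size-of-t}
|\bt_i|=Q^{r-i}/Y\quad(i\le j),\qquad|\bt_i|=Q^{r-i}\quad(i>j).
\end{equation}
From now on the set $\cT$ of \S\ref{poincare} is
$$\cT:=Z(\A)N(\A)\,\bt\,\cK,\qquad\cK:=\prod_{v\mid\infty}\cV_v\times\prod_{v<\infty}K_v.$$

\begin{prop}\label{test-vector}
There is a continuous function $f$ supported on $\cT$, which satisfies \eqref{equivariance} and $\|f\|\ll1$, with the following property. Let $\Pi\in\cA_r$ have central character $\omega$, and assume that $Y=1$ or that $j$ is a break of $\Pi_{v_0}$. Then $\Pi$ contains a smooth form $\varphi_\Pi$ with
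$$|\langle\varphi_\Pi,\cP_f\rangle|\gg Y^{\lambda_j(\Pi_{v_0})},\qquad\|\cD\varphi_\Pi\|^2\ll_{\cD}V_r^{1+\epsilon},$$
for every $\cD$ in the enveloping algebra of $\mathfrak{sl}_r(F_\infty)$.
\end{prop}

\begin{proof}
For finite $v$ we take $W_v$ as in Lemma \ref{finite-place}, scaled so that $\int_{K_v}|W_v(t_v\kappa)|^2d\kappa=\delta(t_v)$. We let $f_v$ be its restriction to $Z(F_v)N(F_v)t_vK_v$. Up to a constant of modulus one, $f_v$ depends only on $\omega_v$. This is clear for $v\notin S$. For $v\in S$ it holds because the Iwahori-fixed line of $\St$ is unique, and an unramified character of the determinant is constant on $N(F_v)t_vK_v$. We adjust the phase of $W_v$ so that $f_v$ is the same for all $\Pi$, and $W_v(1)=1$ for almost all $v$. Then
$$\|f_v\|=\langle W_v,f_v\rangle=1,\qquad\Psi_v(s,W_v)=|\det t_v|_v^sL(s,\Pi_v\times\tilde\Pi_v).$$

For $v\mid\infty$ we take $W_v$ as in Lemma \ref{infinite-place}. We fix a non-zero continuous $h_v\ge0$ on $B_v$ supported in the interior of $\cV_v$, and we put
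$$f_v(zut_vb):=\omega_v(z)\psi_v(u)\delta(t_v)^{1/2}h_v(b),\qquad b\in\cV_v,$$
with $f_v=0$ elsewhere. This is well defined because $\cV_v$ is small. In the coordinate $b$ the quotient measure is $\delta(t_v)^{-1}db$, for a fixed right Haar measure $db$ on $B_v$. So $\|f_v\|\asymp1$. Lemma \ref{infinite-place}(1) gives $|\langle W_v,f_v\rangle|\gg Y^{\lambda_j(\Pi_v)}$ for $v=v_0$, and $|\langle W_v,f_v\rangle|\gg1$ at the other infinite places.

Let $f:=\prod_vf_v$, and let $\varphi_\Pi$ be the form with Whittaker function $\prod_vW_v$. The first bound follows by unfolding. For the second we may assume that $\cD$ is a product of local operators. Then \eqref{norm-formula} and Lemma \ref{infinite-place}(2) give
$$\|\cD\varphi_\Pi\|^2\ll_{\cD}\frac{D^{r/2}}{c_F}\,Q^{r(r-1)/2}\Res_{s=1}L(s,\Pi\times\tilde\Pi).$$
We conclude by \eqref{brauer-siegel}, \eqref{li-bound} and \eqref{defn-Q-V}.
\end{proof}

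\section{Proof of Theorem \ref{density}}

\subsection{Counting cusp forms on \texorpdfstring{$\GL(r)$}{GL(r)}}
The next lemma is the counterpart of \cite[Lemma 3.2]{J}. The product formula takes the place of integrality.

\begin{lemma}\label{no-overlap}
If $Y\le Q^{r-j}$ then $\cN(g)\le 1$ for all $g$.
\end{lemma}

\begin{proof}
Suppose that $\gamma_1g$ and $\gamma_2g$ lie in $\cT$. We have to show that $\gamma:=\gamma_1\gamma_2^{-1}$ lies in $P(F)$. We can write
$$\gamma=z\,u_1\,\bt\kappa\bt^{-1}u_2,\qquad z\in\A^\times,\quad u_1,u_2\in N(\A),\quad\kappa\in\cK\cK^{-1}.$$
Taking determinants gives $|z|=1$. Let the first non-zero entry of the last row of $\gamma$ be in the column $i$. Multiplication by $N(\A)$ on either side does not change this entry. So
$$\gamma_{ri}=z\,\kappa_{ri}\,\bt_i^{-1}.$$
We have $|\bt_i|\ge1$ by \eqref{size-of-t} and the assumption on $Y$. If $i<r$ then $|\kappa_{ri}|_v\le1$ at the finite places and $|\kappa_{ri}|_v<1$ at the infinite places. This contradicts the product formula for $\gamma_{ri}\in F^\times$. Hence $i=r$.
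\end{proof}

\begin{prop}\label{first-count}
We have $|\cA_r/\cX|\ll V_r^{1+\epsilon}$. Moreover, for $v_0\mid\infty$, $1\le j\le r-1$ and $\eta\ge0$ we have
$$|\cA_r(v_0,j,\eta)/\cX|\ll V_r^{1+\epsilon}Q^{-2(r-j)\eta}.$$
\end{prop}

\begin{proof}
By Lemma \ref{twists} we may count the representations with a fixed central character $\omega$. We take $Y=Q^{r-j}$. Lemmata \ref{overlap} and \ref{no-overlap} give $\|\cP_f\|\le\|f\|\ll1$. The forms $\varphi_\Pi$ of Proposition \ref{test-vector} are pairwise orthogonal. So Bessel's inequality yields
$$|\cA_r(v_0,j,\eta)_\omega|\,\frac{Y^{2\eta}}{V_r^{1+\epsilon}}\ll\sum_{\Pi\in\cA_r(v_0,j,\eta)_\omega}\frac{|\langle\varphi_\Pi,\cP_f\rangle|^2}{\|\varphi_\Pi\|^2}\le\|\cP_f\|^2\ll1.$$
This is the second bound. The first follows in the same way with $Y=1$.
\end{proof}

\subsection{From lattices to automorphic representations}

\begin{lemma}\label{transfer}
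Let $\Gamma\in\cL$ and $\cB\subseteq\hat{G}_R$. We say that $\Pi$ meets $\cB$ if $\Pi_\infty|_G$ contains an element of $\cB$. Then
$$\sum_{\pi\in\cB}m_0(\pi,\Gamma)\ll|\{\Pi\in\cA_n\mid\Pi\text{ meets }\cB\}/\cX|.$$
If $S=\emptyset$, the sum of $m(\pi,\Gamma)-m_0(\pi,\Gamma)$ satisfies the same bound, with $\cA_n$ replaced by the set of unitary residual representations of $\GL_n(\A)$ which are unramified at all finite places.
\end{lemma}

\begin{proof}
Let $\mathbf{H}$ be the algebraic group of units of $A$, and let $K':=\hat\Lambda^\times$. We view $G$ as a subgroup of $\mathbf{H}(F_\infty)=\GL_n(F_\infty)$ and consider the group
$$\Gamma^*:=G\cap\mathbf{H}(F)\A^\times K'.$$
If $g=\gamma z\kappa\in\Gamma^*$ then $\gamma$ is determined by $g$ up to $F^\times$, as one sees at an infinite place. So $g\mapsto z$ is a well-defined homomorphism $\Gamma^*\to\cC$. Its kernel is $\Gamma$. Taking reduced norms, we see that its image lies in the finite group $\cC[n]$.

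Thus $L^2(\Gamma\backslash G)$ is the sum of its eigenspaces under $\Gamma^*/\Gamma$, and the character of each eigenspace extends to some $\omega\in\cX$. We extend a function $\varphi$ in this eigenspace to $\mathbf{H}(\A)$ by $\gamma zg\kappa\mapsto\omega(z)\varphi(g)$, and by zero outside the open set $\mathbf{H}(F)\A^\times GK'$. This embeds the eigenspace $G$-equivariantly in $L^2(\mathbf{H}(F)\backslash\mathbf{H}(\A),\omega)^{K'}$, and restriction to $G$ is a left inverse. For $S=\emptyset$ both maps preserve cuspidality, by strong approximation.

The group $F_\infty^\times G$ has index at most $2^a$ in $\mathbf{H}(F_\infty)$. It follows that the discrete spectrum of $L^2(\Gamma\backslash G)$ is spanned by the restrictions to $G$ of the spaces $(\Pi')^{K'}$, where $\Pi'$ runs through the unitary discrete automorphic representations of $\mathbf{H}(\A)$. These occur with multiplicity one \cite{MW,Ba}. Twisting by $\chi\circ\nrd$ with $\chi\in\cX$ does not change the restriction. The finite part of $\Pi'$ has at most one $K'$-fixed line, and $\Pi'_\infty|_G$ has at most $2^a$ constituents. So each orbit of $\cX$ contributes $O(1)$. This proves the lemma for $S=\emptyset$.

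Now let $S\neq\emptyset$. We may discard the one-dimensional $\Pi'$, which restrict to constants. For $v\in S$ we have $\Pi'_v=\chi_v\circ\nrd$ with $\chi_v$ unramified. The global Jacquet--Langlands correspondence \cite[Theorem 5.1]{Ba} is an injection $\Pi'\mapsto\Pi$ into the discrete spectrum of $\GL_n$, compatible with twists. It satisfies $\Pi_v\cong\Pi_v'$ for $v\notin S$, while for $v\in S$ the characters of $\Pi_v$ and $\Pi'_v$ agree up to sign on the regular elliptic set.

Let $v\in S$. In the Grothendieck group $\Pi_v$ is a combination of standard modules with the same cuspidal support, and the properly induced ones vanish on the elliptic set. So $\St\otimes\chi_v$ occurs in this combination. Hence $\Pi_v\otimes\chi_v^{-1}$ is a unitary representation with the cuspidal support of the trivial representation. By a theorem of Casselman \cite[Chapter XI, \S4]{BW} it is either trivial or $\St$. In the first case $\Pi$ is one-dimensional by strong approximation, and then so is $\Pi'$. Thus $\Pi_v=\St\otimes\chi_v$ for all $v\in S$. A residual representation has no generic local component, so $\Pi\in\cA_n$.
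\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
We put $\theta:=1-2/p$. For $\theta=0$ the bound \eqref{density-cusp} follows from Lemma \ref{transfer} and the first part of Proposition \ref{first-count}. Let $\theta>0$. By Lemma \ref{exponent-vs-p} every $\Pi$ that we have to count lies in one of the sets $\cA_n(v,j,\theta j(n-j)/2)$ with $j\le n/2$. So the left side of \eqref{density-cusp} is
$$\ll V^{1+\epsilon}\max_{1\le j\le n/2}Q^{-\theta j(n-j)^2}.$$
The function $j(n-j)^2$ increases up to $n/3$ and then decreases, so on $[1,n/2]$ it is at least $\min((n-1)^2,n^3/8)$. This equals $(n-1)^2$ for $n\ge6$. For $n=3,4,5$ the minimum over the integers $j\le n/2$ is $4,8,16$ respectively. In all cases the minimum is $\alpha_n(n^2-1)/2$, and \eqref{density-cusp} follows from \eqref{volume}.

For \eqref{density-disc} it remains to treat the residual spectrum when $S=\emptyset$. By \cite{MW} a residual representation $\Pi$ is attached to a factorization $n=rl$ with $l\ge2$ and a unitary cuspidal representation $\tau$ of $\GL_r(\A)$, compatibly with twists. If $r=1$ it gives the trivial representation of $G$, so we assume that $r\ge2$. The representation $\tau$ is unramified at the finite places, and it lies in $\cA_r$ after we enlarge $R$ in terms of $G$ and $R$. By Proposition \ref{first-count} the number of orbits of such $\Pi$ is
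\begin{equation}\label{residual-count}
\ll D^{(r^2-1)/2+\epsilon}\ll V^{1/4+\epsilon}.
\end{equation}

The exponents of $\Pi_v$ are the sums of an exponent of $\tau_v$ and an entry of $\rho_l$. We claim that $4\lambda_j(\tau_v)\le j(r-j)$ for $j\le r/2$. For $r=2$ this holds because $7/64<1/4$. For $r\ge3$ it follows from \eqref{towards-ramanujan} and $r-j\ge2$. So the vector of exponents of $\tau_v$ lies in the convex hull of the permutations of $\frac12\rho_r$. Also $\rho_l$ lies in the convex hull of the permutations of $\frac r2\rho_l$. The entries of $\rho_n$ are exactly the sums of an entry of $\rho_r$ and an entry of $r\rho_l$. Hence the vector of exponents of $\Pi_v$ lies in the convex hull of the permutations of $\frac12\rho_n$.

By Lemma \ref{exponent-vs-p} these representations contribute only if $\theta\le1/2$. In that range \eqref{residual-count} is $O(V^{1-3\theta/2+\epsilon})$, which proves \eqref{density-disc}. Finally, \eqref{hypothesis} follows because $\alpha_n\ge1$ and the trivial representation has multiplicity one.
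\end{proof}

\section{Proof of Theorem \ref{rank-free}}

\subsection{Auxiliary lemmata}
We now take $Y$ beyond the range of Lemma \ref{no-overlap}. For $T>1$ we define
$$\cS_T:=\{g\in[\GL_r]\mid\mu_{i+1}(g)-\mu_i(g)\le\log T\text{ for }1\le i\le r-1\}.$$
The first lemma shows that our cusp forms are negligible outside $\cS_T$ once $T$ is slightly larger than $Q$.

\begin{lemma}\label{decay}
Let $\varphi=\varphi_\Pi$ be as in Proposition \ref{test-vector}, and let $T>Q$. For every integer $l\ge0$ we have
$$\int_{[\GL_r]\setminus\cS_T}|\varphi(g)|^2dg\ll_l(T/Q)^{-2l/d}\,V_r^{1+\epsilon}.$$
\end{lemma}

\begin{proof}
It suffices to treat, for each $i$, the set on which $\mu_{i+1}-\mu_i>\log T$. Let $E$ be the span of the last $i$ basis vectors, and let $P_i$ be its stabilizer. The unipotent radical $U$ of $P_i$ consists of the matrices
$$u(X):=\begin{pmatrix}I_{r-i}&X\\&I_i\end{pmatrix}.$$
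Let $\Omega_i$ be the set of $g\in\GL_r(\A)$ for which $\mu_{\min}(F^r/E)-\mu_{\max}(E)>\log T$. By the two facts in \S\ref{heights}, the set under consideration is identified with $Z(\A)P_i(F)\backslash\Omega_i$. Left multiplication by $U(\A)$ changes neither the norms on $E$ nor those on $F^r/E$. So it preserves $\Omega_i$.

Let $g=u\,\diag(m_1,m_2)\,\kappa\in\Omega_i$, where $u\in U(\A)$ and $\kappa\in\prod_vK_v$. For an $i\times(r-i)$ matrix $\xi$ over $F$ we put
$$\varphi_\xi(g):=\int_{U(F)\backslash U(\A)}\varphi(u(X)g)\overline{\psi(\tr\,\xi X)}\,dX,\qquad\xi':=m_2^{-1}\xi m_1.$$
Then $\varphi_0=0$ by cuspidality, and
\begin{equation}\label{right-equivariance}
\varphi_\xi(g\kappa^{-1}u(X)\kappa)=\psi(\tr\,\xi'X)\,\varphi_\xi(g).
\end{equation}
Suppose that $\varphi_\xi(g)\neq0$. Right multiplication by $\xi$ is a non-zero map $E\to F^r/E$, and its operator norm at $v$ is the operator norm $\|\xi'_v\|_v$ of the matrix $\xi'_v$. So \eqref{slope-inequality} gives $\prod_v\|\xi'_v\|_v>T$.

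At a finite place $\varphi$ is fixed by the principal congruence subgroup of level $\mathfrak{p}_v^{c_v}$, which is normal in $K_v$. Hence \eqref{right-equivariance} forces $\|\xi_v'\|_v\le q_v^{c_v+d_v}$. It follows that $\prod_{v\mid\infty}\|\xi'_v\|_v>T/Q$, so the Euclidean norm of $\xi'_\infty$ is $\gg(T/Q)^{1/d}$.

We differentiate \eqref{right-equivariance} $l$ times in each archimedean coordinate of $X$. As $\kappa$ lies in a compact group, we obtain
$$|\varphi_\xi(g)|^2\ll_l(T/Q)^{-2l/d}\sum_{\cD}|(\cD\varphi)_\xi(g)|^2,$$
where $\cD$ runs through the monomials of degree $l$ in a fixed basis of $\mathfrak{sl}_r(F_\infty)$. Summing over $\xi$ and using Parseval's identity gives
$$\int_{U(F)\backslash U(\A)}|\varphi(ug)|^2du\ll_l(T/Q)^{-2l/d}\sum_{\cD}\int_{U(F)\backslash U(\A)}|\cD\varphi(ug)|^2du.$$
We integrate over $Z(\A)U(\A)P_i(F)\backslash\Omega_i$ and apply the bound for $\|\cD\varphi\|$ from Proposition \ref{test-vector}.
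\end{proof}

\begin{lemma}\label{lines}
Let $g\in\GL_r(\A)$ and $h>0$. The number of lines $E_1\subset F^r$ with $H_g(E_1)\le h$ is
$$\ll D^{1/2+\epsilon}\max_{E\subseteq F^r}\frac{h^{\dim E}}{H_g(E)},$$
where $E$ runs through all subspaces.
\end{lemma}

\begin{proof}
Multiplying $g$ by a scalar, we may assume that $h=1$. For $z\in\A^1$ we call $x\in F^r$ \emph{$z$-short} if $\|xzg\|_v\le1$ at the finite places and $\|xzg\|_v\le2$ at the infinite places.

Let $Fx$ be a line of height at most $1$. There is $z_0\in\A^1$ with $\|xz_0g\|_v\le1$ for all $v$. So the set of $z\in\A^1$ for which $x$ is $z$-short has measure $\gg1$. By unfolding, the number of lines is therefore
$$\ll\int_{F^\times\backslash\A^1}|\{0\neq x\in F^r\mid x\text{ is }z\text{-short}\}|\,dz.$$
In view of \eqref{brauer-siegel} it suffices to show, for fixed $z$, that the number of $z$-short vectors is $O(1/H_g(E))$, where $E$ is their span. We use the norms defined by $zg$, which give the same heights as $g$.

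We choose a basis $x_1,\dots,x_i$ of $E$ consisting of short vectors, and we let $E^{(l)}$ be the span of $x_1,\dots,x_l$. The line $E^{(l)}/E^{(l-1)}$ contains the image of $x_l$, so its height $h_l$ is $O(1)$. Consider the points of this line with norm at most $1$ at the finite places and $O(1)$ at the infinite places. They lie in a ball of radius $O(1)$ in a Euclidean space of dimension $d$. For the difference of two distinct such points, the product of the archimedean norms is at least $h_l$. So their mutual distances are $\gg h_l^{1/d}$, and their number is $O(1/h_l)$.

Two vectors of bounded norms in $E^{(l)}$ with the same image in this line differ by a vector of bounded norms in $E^{(l-1)}$. By induction the number of short vectors is $\ll\prod_lh_l^{-1}=1/H_g(E)$.
\end{proof}

\begin{lemma}\label{overlap-bound}
We have $\cN(g)\ll DY^r$ for all $g$. For $g\in\cS_T$ with $T>Q$ we have
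$$\cN(g)\ll D^{1/2+\epsilon}(T/Q)^{r^2}\max_{0\le i\le r}Y^{ij/r}Q^{-i(i-1)/2}.$$
\end{lemma}

\begin{proof}
For $g=zu\bt\kappa\in\cT$ we have $H_g(Fe_r)\asymp|z|$, and $|\det g|=|z|^rQ^{r(r-1)/2}Y^{-j}$ by \eqref{size-of-t}. The cosets $P(F)\gamma$ correspond to the lines $Fe_r\gamma$. So for any $g$, the cosets counted by $\cN(g)$ give distinct lines of height $O(h(g))$, where
$$h(g):=|\det g|^{1/r}\,Y^{j/r}Q^{-(r-1)/2}.$$
Lemma \ref{lines} gives
\begin{equation}\label{overlap-by-heights}
\cN(g)\ll D^{1/2+\epsilon}\max_E\frac{h(g)^{\dim E}}{H_g(E)}.
\end{equation}

For the first bound we may assume that $g=u\bt\kappa\in\cT$, so that $h(g)=1$. Let $I$ be the set of pivot columns in an echelon basis of $E$. The corresponding Pl\"ucker coordinate lies in $F^\times$, and right multiplication by $u$ does not change it. Hence $H_g(E)\gg\prod_{i\in I}|\bt_i|\ge Y^{-r}$, and the first bound follows.

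Now let $g\in\cS_T$ and $\dim E=i$. We have
$$\frac ir\sum_{l=1}^r\mu_l-\sum_{l=1}^i\mu_l=\frac1r\sum_{l\le i<l'}(\mu_{l'}-\mu_l)\le\frac{\log T}{r}\sum_{l\le i<l'}(l'-l)=\frac{i(r-i)}{2}\log T.$$
Since $E$ lies on or above the polygon, $H_g(E)\ge|\det g|^{i/r}T^{-i(r-i)/2}$. Inserting this in \eqref{overlap-by-heights} proves the second bound.
\end{proof}

\subsection{Counting with a long amplifier}

\begin{prop}\label{second-count}
Let $v_0\mid\infty$, $1\le j\le r-1$ and $\eta\ge0$. For every integer $0\le k\le r$ we have
$$|\cA_r(v_0,j,\eta)/\cX|\ll V_r^{1+\epsilon}D^{1/2}Q^{k(k+1)/2-2rk\eta/j}.$$
\end{prop}

\begin{proof}
By Lemma \ref{twists} we may again fix the central character $\omega$. We take
$$Y:=Q^{rk/j},\qquad T:=CQ^{1+\epsilon},$$
where $C>1$ is a large constant. Lemma \ref{overlap} and the first bound of Lemma \ref{overlap-bound} give $\|\cP_f\|\ll Q^{O(1)}$, with an exponent depending only on $r$. We apply Lemma \ref{decay} with $l$ large in terms of $r$, $d$ and $\epsilon$. By Cauchy--Schwarz, the complement of $\cS_T$ then contributes $O(C^{-1})$ to $\langle\varphi_\Pi,\cP_f\rangle$. If $C$ is large enough, Proposition \ref{test-vector} therefore gives
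$$|\langle\varphi_\Pi,1_{\cS_T}\cP_f\rangle|\gg Y^\eta,\qquad\Pi\in\cA_r(v_0,j,\eta)_\omega.$$

On the other hand, the maximum of $ik-i(i-1)/2$ over the integers $i$ is $k(k+1)/2$. So Lemma \ref{overlap} and the second bound of Lemma \ref{overlap-bound} give
$$\|1_{\cS_T}\cP_f\|^2\ll D^{1/2}Q^{k(k+1)/2+O(\epsilon)}.$$
We apply Bessel's inequality to $1_{\cS_T}\cP_f$, as in the proof of Proposition \ref{first-count}, and rename $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank-free}]
The case $\sigma=0$ is contained in Theorem \ref{density}, so let $\sigma>0$. By Lemma \ref{transfer} we have to count the orbits of those $\Pi\in\cA_n$ for which $\sigma_1(\Pi_v)\ge\sigma$ at some $v\mid\infty$. Let $j$ be the multiplicity of the largest exponent of $\Pi_v$. Then $j$ is a break, and $\Pi\in\cA_n(v,j,j\sigma)$.

Since $j(n-j)\ge n-1$, Proposition \ref{first-count} bounds the number of orbits by
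$$O(V^{1+\epsilon}Q^{-s_1}),\qquad s_1:=2\sigma(n-1).$$
Next we put $x:=2\sigma n\le n$ and $k:=\lfloor x\rfloor$. With $y:=x-k\in[0,1)$ we have
$$\frac{k(k+1)}{2}-kx=\frac{x-x^2+y^2-y}{2}\le\frac{x-x^2}{2}.$$
As $D\le Q$, Proposition \ref{second-count} bounds the number of orbits by
$$O(V^{1+\epsilon}Q^{-s_2}),\qquad s_2:=\frac{x^2-x-1}{2}.$$
Let $s:=\max(s_1,s_2)\ge0$. By \eqref{volume} we have $Q^{-s}\le V^{-2s/(n^2-1)}$. So it remains to check that $2s/(n^2-1)\ge\beta$.

First, since $x\le n$,
$$\frac{2s_2}{n^2-1}\ge\frac{x^2}{n^2}-\frac{x+1}{n^2-1}\ge4\sigma^2-\frac{1}{n-1}.$$
Next, if $x\ge3$ then $x^2-x-1\ge x^2/2$, and so $2s_2/(n^2-1)\ge2\sigma^2$. Finally, if $x\le3$ then $n\ge3$ gives
$$\frac{2s_1}{n^2-1}=\frac{4\sigma}{n+1}\ge\frac{3\sigma}{n}\ge\frac{x\sigma}{n}=2\sigma^2.$$
This completes the proof.
\end{proof}

\begin{thebibliography}{FHMM}

\bibitem[AC]{AC} J. Arthur, L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton University Press, 1989.

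\bibitem[As]{As} E. Assing, \emph{A density theorem for Borel-type congruence subgroups and arithmetic applications}, arXiv:2303.08925.

\bibitem[AB]{AB} E. Assing, V. Blomer, \emph{The density conjecture for principal congruence subgroups}, Duke Math. J. 173 (2024).

\bibitem[ABN]{ABN} E. Assing, V. Blomer, P. D. Nelson, \emph{Local analysis of the Kuznetsov formula and the density conjecture}, arXiv:2404.05561.

\bibitem[AJ]{AJ} E. Assing, S. Jana, \emph{On the spectral aspect density hypothesis and application}, arXiv:2504.12150.

\bibitem[Ba]{Ba} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008), 383--438.

\bibitem[BK]{BK} E. M. Baruch, M. Karameris, \emph{Iwahori spherical Whittaker functions for Steinberg representations}, arXiv:2407.01448.

\bibitem[Bl]{Bl} V. Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. 232 (2023).

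\bibitem[BB]{BB} V. Blomer, F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011), 581--605.

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[FHMM]{FHMM} M. Fr\k{a}czyk, G. Harcos, P. Maga, D. Mili\'cevi\'c, \emph{The density hypothesis for horizontal families of lattices}, Amer. J. Math. 146 (2024); arXiv:2007.13961.

\bibitem[GK]{GK} K. Golubev, A. Kamber, \emph{On Sarnak's density conjecture and its applications}, Forum Math. Sigma 11 (2023).

\bibitem[Gr]{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984), 600--634.

\bibitem[HT]{HT} G. Harcos, J. Thorner, \emph{A new zero-free region for Rankin--Selberg $L$-functions}, J. Reine Angew. Math. (2025); arXiv:2303.16889.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

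\bibitem[Iw]{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[Ja]{Ja} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489 (2009), 57--172.

\bibitem[JPSS]{JPSS} H. Jacquet, I. I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983), 367--464.

\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981), 499--558.

\bibitem[J]{J} S. Jana, \emph{Applications of analytic newvectors for $\GL(n)$}, Math. Ann. 380 (2021); arXiv:2001.09640.

\bibitem[Ka]{Ka} M. Karameris, \emph{Parahoric spherical Whittaker functions}, arXiv:2610.40021.

\bibitem[Kn]{Kn} A. W. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.

\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), 727--755.

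\bibitem[LP]{LP} J. D. Lichtman, A. Pascadi, \emph{Density theorems for $\GL_n$ via Rankin--Selberg $L$-functions}, arXiv:2408.13682.

\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2 (1999), 301--310.

\bibitem[Ma]{Ma} J. Matz, \emph{Limit multiplicities for $\SL_2(\cO_F)$ in $\SL_2(\R^{r_1}\oplus\C^{r_2})$}, Groups Geom. Dyn. 13 (2019).

\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 605--674.

\bibitem[MS]{MS} W. M\"uller, B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004), 58--93.

\bibitem[Pr]{Pr} G. Prasad, \emph{Volumes of $S$-arithmetic quotients of semi-simple groups}, Publ. Math. IH\'ES 69 (1989), 91--117.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Diophantine problems and linear groups}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), 459--471.

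\bibitem[SX]{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\end{thebibliography}

\end{document}
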